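\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,mathtools,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{main}{Main Theorem}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notn}[equation]{Notation}
\newtheorem{rmk}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\newtheorem*{conv}{Convention}

\newcommand{\F}{\mathbb{F}_p}
\newcommand{\kk}{\Bbbk}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Einf}{\mathbb{E}_\infty}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\tpi}{\widetilde{\pi}}
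\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\infl}{inf}
\DeclareMathOperator*{\colim}{colim}

\title{Equivariant Power Operations and $p$-adic Homotopy Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite $p$-group. We prove that Bredon cochains with constant coefficients in $\overline{\mathbb F}_p$ embed the $p$-complete $G$-spaces of finite type fully faithfully into $\Einf$-algebras in genuine $G$-spectra, and we prove a corresponding statement for every finite group. The algebras are not equipped with norms. It follows that this multiplicative structure determines every operation in $\mathrm{RO}(G)$-graded mod $p$ Bredon cohomology, stable or unstable, including the norms. The proof turns on a genuine Steenrod operation of negative degree. The same operation gives a short proof of the generalized Sullivan conjecture.
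\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Steenrod's squaring operations \cite{Ste} record the failure of the cup product to commute on the level of cochains. They turned out to be the first layer of a much richer structure, that of an $\Einf$-algebra, and it became a basic problem to decide how much of a space this structure remembers. Sullivan \cite{Sul} gave the answer over the rationals. In 2001, Mandell \cite{Man01} gave the answer at a prime: cochains with coefficients in $\kk:=\overline{\mathbb F}_p$ embed nilpotent $p$-complete spaces of finite type fully faithfully into $\Einf$-algebras. Thus the structure which produces the Steenrod operations also produces every other $p$-adic invariant.

When a finite group $G$ acts, ordinary cohomology is replaced by Bredon cohomology \cite{Bre}. With constant coefficients it is represented by the genuine $G$-spectra $\HH:=\HH\underline{\mathbb F}_p$ and $\HH_\kk:=\HH\underline{\kk}$. The {\bf Bredon cochains} of a $G$-space $X$ are the function spectra
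\[ A(X):=F(X_+,\HH),\qquad A_\kk(X):=F(X_+,\HH_\kk). \]
They carry a hierarchy of multiplications, indexed by the $\mathcal N_\infty$-operads of \cite{BlH}, the richest of which includes the norms of \cite{HHR}. Bhattacharya, Waugh, Zeng and Zou \cite{BWZZ} used this structure to construct genuine Steenrod operations for all finite groups, with geometric applications in view, and they conjectured that their operations generate all stable ones. Explicit calculations of operations are hard even for cyclic groups \cite{HK,Pet,Pan}. Behind that conjecture stands the equivariant form of Mandell's problem. Does the multiplication on Bredon cochains account for all operations, and does it determine the $G$-space?

Two partial answers are known. Mandell \cite{Man02} proved an equivariant version of his theorem for the diagram of cochain algebras of all the fixed sets $X^K$. There the fixed sets and the inclusions between them are part of the input, whereas the $K$-fixed points of $A(X)$ are the cochains on the orbit space $X/K$. Secondly, for a \emph{finite} complex with an action of a $p$-group, the Sullivan conjecture \cite{Mil,DMN,Car,Lan} recovers the fixed sets from the Borel homotopy type. Burklund and Subramanian \cite{BS} recently gave an algebraic form of this for $G=C_p$. Such methods do not extend to infinite complexes, since $EG$ and a point have the same Borel cochains. But operations are represented by Eilenberg--MacLane spaces, so infinite complexes cannot be avoided.

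\medskip
In this paper, we solve the problem for all $G$-spaces of finite type. We use only the \emph{weakest} multiplication in the hierarchy. Thus $\CAlg(\HH)$ and $\CAlg(\HH_\kk)$ denote the $\infty$-categories of commutative algebra objects in modules over $\HH$ and $\HH_\kk$, with no norms.

\begin{defn}
A $G$-space $X$ is of {\bf finite type} if $H_i(X^P;\F)$ is finite for all $i$ and all $p$-subgroups $P\subset G$. It is {\bf $p$-complete} if each such $X^P$ maps by an equivalence to its Bousfield--Kan completion $(X^P)^\wedge_p$. We write $\Fc_p$ for the family of $p$-subgroups of $G$.
\end{defn}

\begin{main}\label{main1}
Suppose $G$ is a finite group and $X$ is a $p$-complete $G$-space of finite type. Then for every $G$-space $Y$, taking cochains gives an equivalence
\[ \Map^G(E\Fc_p\times Y,\,X)\xrightarrow{\ \simeq\ }\Map_{\CAlg(\HH_\kk)}\big(A_\kk(X),A_\kk(Y)\big). \]
In particular, when $G$ is a $p$-group, $A_\kk$ is fully faithful on $p$-complete $G$-spaces of finite type. Two such spaces $X$ and $Y$ are $G$-equivalent if and only if $A(X)\simeq A(Y)$ in $\CAlg(\HH)$.
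\end{main}

\begin{rmk}
The factor $E\Fc_p$ is necessary, because $Y$ and $E\Fc_p\times Y$ have the same cochains. The model is algebraic, as $\HH$-modules form the derived category of permutation $\F G$-modules \cite{Fuh}.
\end{rmk}

We deduce Main Theorem~\ref{main1} from a formula for fixed points which needs no completeness or nilpotence hypothesis:

\begin{main}\label{main2}
Suppose $G$ is a finite $p$-group and $X$ is a $G$-space of finite type. Then there is a natural equivalence of spaces under $X^G$
\[ \Map_{\CAlg(\HH)}\big(A(X),\HH_\kk\big)\simeq (X^G)^\wedge_p. \]
\end{main}

The operations of \cite{BWZZ} are built from norms, and a map in $\CAlg(\HH)$ has no evident reason to respect them. Nevertheless it does. By a {\bf cohomology operation} we mean a natural transformation
\[ \HH_K^{\alpha}(-;\underline{\mathbb F}_p)\longrightarrow \HH_L^{\beta}(-;\underline{\mathbb F}_p) \]
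of set-valued functors on the homotopy category of $G$-spaces, where $K,L\subset G$, $\alpha\in\mathrm{RO}(K)$ and $\beta\in\mathrm{RO}(L)$.

\begin{main}\label{main3}
Suppose $G$ is a finite group and $X$, $Y$ are arbitrary $G$-spaces. Then every map $A(X)\to A(Y)$ in $\CAlg(\HH)$ commutes with every cohomology operation. In particular, it commutes with the norms and with the whole $G$-equivariant Steenrod algebra.
\end{main}

Here is the idea of the proof. Up to colimits, every cochain algebra of finite type is built from those of the coinduced spaces $\Map(G/K,K(\F,n))$. For $K\neq G$, isotropy separation reduces the study of maps out of such an algebra to the equation $P^0z=z$ in a certain algebra over $\Phi^G\HH$. The Dyer--Lashof operation $P^0$ in this equation is formed with respect to an unusual $\F$-algebra structure on $\Phi^G\HH$, which comes from the norm $N_K^G$. We identify it with the geometric fixed points of a genuine Steenrod operation that \emph{lowers} degree by a nonzero representation. That operation vanishes on spaces, so the equation has only the trivial solution (Theorem~\ref{thm:vanish}).

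The same vanishing reproves a celebrated theorem of Miller, Carlsson, Lannes and Dwyer--Miller--Neisendorfer:

\begin{cor}[Generalized Sullivan conjecture]\label{cor:sullivan}
If $G$ is a finite $p$-group and $X$ is a finite $G$-CW complex, then $(X^G)^\wedge_p\to (X^\wedge_p)^{hG}$ is an equivalence.
\end{cor}

The idea of mapping cochain algebras into a Tate construction, and of studying such maps through $P^0$, is taken from \cite{BS}. That paper derives the nilpotent case of the Sullivan conjecture from the Segal conjecture for $C_p$. Our argument uses neither the Segal conjecture nor the theory of unstable modules. The reduction to Eilenberg--MacLane spaces follows the outline of \cite{Man01}. Our operation is formed as in \cite{BWZZ}, by slanting a genuine power operation with a homology class. We neither use nor prove the conjecture of \cite{BWZZ}, and we leave the following open.

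\begin{question}
Which objects of $\CAlg(\HH_\kk)$ are cochain algebras? Does Main Theorem~\ref{main1} also compute the spaces of maps of algebras over the other $\mathcal N_\infty$-operads?
\end{question}

\begin{notn} Throughout:
\begin{itemize}
\item $\otimes$ and $(-)^\vee$ are the tensor product and the dual of $\HH$-modules, so that $A(X)=(\HH\wedge X_+)^\vee$;
\item $C_*$ and $C^*$ are nonequivariant chains and cochains over $\F$;
\item $\KK_n$ is $K(\F,n)$ with the trivial action;
\item $\Pc$ is the family of proper subgroups of $G$, and $\tE\Fc$ is the cofiber of $E\Fc_+\to S^0$ for any family $\Fc$;
\item a $G$-spectrum is {\bf geometric} if it restricts to zero on every proper subgroup;
\item $\infl$, $N_K^G$ and $\Phi^K$ are inflation, norm and geometric fixed points.
\end{itemize}
\end{notn}

\begin{conv}
We work in $\infty$-categories and identify a ring with its Eilenberg--MacLane spectrum. The group $G$ is a finite $p$-group, except in the proofs of Main Theorems~\ref{main1} and~\ref{main3}.
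\end{conv}

\subsection*{Organization of the paper}
In Section~\ref{sec:cochains}, we prove K\"unneth and Eilenberg--Moore theorems for Bredon cochains and find generators for cochain algebras. In Section~\ref{sec:operation}, we construct the operation of negative degree. In Section~\ref{sec:maps}, we prove the Main Theorems and Corollary~\ref{cor:sullivan}.

\section{Cochains on $G$-spaces of finite type}\label{sec:cochains}

Tensor products and geometric fixed points need not commute with dualizing an infinite complex. In this section, we show that no such problem arises for the functors we need, by mapping $\HH\wedge X_+$ to compact modules.

We first recall some standard facts. A $G$-spectrum is $n$-connective if its homotopy Mackey functors vanish below degree $n$. This can be tested on the geometric fixed points for all subgroups. We call a map $n$-connective if its fiber is. The dual of an $n$-connective $\HH$-module has homotopy only in degrees $\le -n$. The compact $\HH$-modules form the thick subcategory generated by the modules $\HH\wedge G/K_+$. They are dualizable, and they have finitely many nonzero homotopy Mackey functors, each with finite values.

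Norms, inflations and geometric fixed points are symmetric monoidal and preserve filtered colimits. We use their compatibilities as in \cite[Appendices A, B]{HHR} and \cite[\S9]{BH}. Apart from the double coset formula and compatibility with inflation, we need the equivalence
\begin{equation}\label{eq:diag}
\Phi^{G}N_{\Delta}^{\Gamma}\simeq N_{\Delta G/G}^{\Gamma/G}\,\Phi^{\Delta\cap G}
\end{equation}
for a subgroup $\Delta$ and a normal subgroup $G$ of a finite group $\Gamma$. The spectra $\HH$ and $\HH_\kk$ are $\Einf^G$-rings, that is, commutative rings with all norms \cite{Ull}.

\subsection{Approximation by compact modules}

\begin{defn}
An $\HH$-module $M$ is {\bf approximable} if for every $n$ there is an $n$-connective map from $M$ to a compact module.
\end{defn}

\begin{lem}\label{lem:approx}\leavevmode
\begin{enumerate}
\item Approximable modules are closed under shifts, cofibers, tensor products and induction from subgroups. A module which admits an $n$-connective map to an approximable module for every $n$ is approximable.
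\item An approximable module $M$ is bounded below and has finite homotopy groups. It maps to a tower $\{M_j\}$ of compact modules so that the connectivity of $M\to M_j$ tends to infinity, and $M^\vee\simeq\colim M_j^\vee$.
\end{enumerate}
\end{lem}

\begin{proof}
A compact module $N'$ is bounded above. Hence any map $M\to N'$ extends over any sufficiently connective map $M\to M'$. This produces the tower in (2), and the rest of (2) follows from the facts recalled above.

Given $M\to N$ with both modules approximable, choose an approximation $N\to N'$. Then choose an approximation $M\to M'$ over which $M\to N'$ extends. The cofiber of $M'\to N'$ approximates the cofiber of $M\to N$. Tensor products and induction preserve compactness and connectivity, and approximable modules are bounded below. This gives the other closure properties. The last assertion of (1) follows by composing maps.
\end{proof}

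\begin{notn}
Let $\mathcal D$ be the $\infty$-category of presheaves of $\F$-module spectra on the orbit category of $G$. Its heart is the category of coefficient systems. A $G$-space $X$ gives an object $\underline C(X)\colon G/K\mapsto C_*(X^K)$. Let $L$ be the $\F$-linear colimit-preserving functor from $\mathcal D$ to $\HH$-modules with $L\,\underline C(X)=\HH\wedge X_+$. It preserves connectivity, because the connective objects of $\mathcal D$ are generated under colimits by the $\underline C(G/K)$.
\end{notn}

The next result is close in spirit to the finite permutation resolutions of Balmer and Gallauer \cite{BG23}.

\begin{prop}\label{prop:approx}
If $X$ is of finite type, then $\HH\wedge X_+$ is approximable.
\end{prop}

\begin{proof}
Let $S_K$ be the coefficient system with value $\F$ on orbits isomorphic to $G/K$ and value $0$ on the others. Since Weyl groups are $p$-groups, a coefficient system with finite values has a finite filtration with quotients of the form $S_K$. By Lemma~\ref{lem:approx}(1), applied to the Postnikov tower of $\underline C(X)$, it suffices to show that each $L(S_K)$ is approximable.

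We induct on $|K|$, for all $G$ at once. The system $S_K$ is induced from the normalizer of $K$, so we may assume that $K$ is normal. Let $\Fc$ be the family of subgroups of $K$ and $\Fc'$ the family of proper subgroups of $K$. Then
\[ L(S_K)\simeq(\HH\wedge E\Fc_+)\otimes(\HH\wedge\tE\Fc'). \]
The second factor is approximable by induction, as $\underline C(E\Fc')$ is a finite extension of systems $S_Q$ with $|Q|<|K|$.

For the first factor, put $V=\mathbb R[G/K]$ and $d=\dim V$. The mod $p$ fundamental cycle of $S^V$ is $G$-invariant. It defines a map $\Sigma^{d-V}\HH\to\HH$ which is an equivalence on restriction to $K$. Its $m$-th power gives the equivalence in
\[ E\Fc_+\wedge\HH\simeq E\Fc_+\wedge\Sigma^{m(d-V)}\HH\longrightarrow\Sigma^{m(d-V)}\HH. \]
The target is compact. The geometric $Q$-fixed points of the cofiber vanish if $Q\subset K$. Otherwise they are $\Sigma^{m(d-\dim V^Q)}\Phi^Q\HH$, with $\dim V^Q<d$. So the cofiber is $m$-connective.
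\end{proof}

\subsection{Products, fixed points and norms}

\begin{notn}
Put $R=\Phi^G\HH$. This is a connective $\Einf$-ring, and $\pi_0R=\F$ because transfers from proper subgroups vanish in $\underline{\mathbb F}_p$. The functor $\Phi^G$ identifies geometric $\HH$-modules with $R$-modules. Define
\[ \Psi(M)=\F\otimes_R\Phi^GM. \]
This is the modular fixed point functor of \cite{BG25,Fuh}; compare the modified geometric fixed points of \cite{BWZZ}. It is symmetric monoidal, preserves colimits, and satisfies $\Psi(\HH\wedge X_+)=C_*(X^G)$ and $\Psi(\HH_\kk)=\kk$.

For $K\subset G$ and an $\HH$-module $M$ in $K$-spectra, put
\[ \NN(M)=\HH\otimes_{N_K^G\HH}N_K^GM. \]
For a space $Y$ with trivial action, $\NN(\HH\wedge Y_+)=\HH\wedge\Map(G/K,Y)_+$.
\end{notn}

\begin{cor}\label{cor:formulas}
Let $X$ be a $G$-space of finite type, $X'$ any $G$-space, and $Y$ a space of finite type with trivial action. The following natural maps of algebras are equivalences:
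\begin{enumerate}
\item $A(X)\otimes A(X')\to A(X\times X')$;
\item $\Psi A(X)\to C^*(X^G)$;
\item $\HH_\kk\otimes A(X)\to A_\kk(X)$ and $\HH\otimes_{\F}C^*(Y)\to A(Y)$;
\item $\NN(A(Y))\to A(\Map(G/K,Y))$, where $A(Y)$ is formed in $K$-spectra.
\end{enumerate}
\end{cor}

\begin{proof}
Let $M$ be connective and approximable, with tower $\{M_j\}$. We may take the $M_j$ to be connective. For any connective $N$,
\[ M^\vee\otimes N^\vee\simeq\colim M_j^\vee\otimes N^\vee\simeq\colim\,(M_j\otimes N)^\vee\simeq(M\otimes N)^\vee . \]
With Proposition~\ref{prop:approx}, this proves (1).

Each of the other maps has the form $\mathbf F(M^\vee)\to\mathbf F(M)^\vee$. Here $\mathbf F$ is a symmetric monoidal functor which preserves filtered colimits and takes values in modules over $\F$, $\HH$ or $\HH_\kk$. Thus $\mathbf F(M^\vee)\simeq\colim\mathbf F(M_j)^\vee$, and it suffices to see that the connectivity of $\mathbf F(M)\to\mathbf F(M_j)$ tends to infinity. This is clear in (2) and (3). In (4) it holds because each $\Phi^QN_K^GM$ is a finite smash product of geometric fixed points of $M$.
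\end{proof}

\subsection{Generators for cochain algebras}

\begin{lem}\label{lem:EM}
Let $F\to E\to B$ be a fiber sequence of based $G$-spaces of finite type. Suppose that each $B^Q$ is connected and that its fundamental group is a finite $p$-group. Then $A(E)\otimes_{A(B)}\HH\to A(F)$ is an equivalence.
\end{lem}

\begin{proof}
Let $E\times B^\bullet$ be the cobar construction. By Corollary~\ref{cor:formulas}(1), the source is
\[ |A(E\times B^\bullet)|\simeq\colim_s\big(L\Tot_s\underline C(E\times B^\bullet)\big)^\vee . \]
Let $U_s\in\mathcal D$ be the fiber of $\underline C(F)\to\Tot_s\underline C(E\times B^\bullet)$. We must show that $\colim L(U_s)^\vee=0$.

Since the $B^Q$ are connected, the partial totalizations are connective, and so each $U_s$ is $(-1)$-connective. The group $\pi_1B^Q$ acts nilpotently on each $H_i(F^Q;\F)$. Under this hypothesis, Dwyer's convergence theorem \cite{Dwy} says that the towers $\{H_iU_s(G/Q)\}_s$ are pro-zero. By induction on Postnikov sections, the tower $\{\tau_{\le i}U_s\}_s$ is pro-zero for every $i$. Any class in $\pi^Q_{-i}L(U_s)^\vee$ is pulled back from $L(\tau_{\le i}U_s)$, and so it dies in the colimit.
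\end{proof}

\begin{notn}
Let $\TT(X)=\Omega^\infty(\HH\wedge X_+)$. This is a monad on $G$-spaces. The coaugmented cosimplicial object $X\to\TT^{\bullet+1}X$ splits after applying $\HH\wedge(-)_+$. Realizations of algebras are computed on modules, so in $\CAlg(\HH)$ we have
\begin{equation}\label{eq:BK}
A(X)\simeq|A(\TT^{\bullet+1}X)|.
\end{equation}
\end{notn}

\begin{prop}\label{prop:gen}
Let $\mathcal A\subset\CAlg(\HH)$ be a full subcategory which is closed under colimits and contains $A(\Map(G/K,\KK_n))$ for all $K\subset G$ and $n\ge1$. Then $\mathcal A$ contains $A(X)$ for every $X$ of finite type.
\end{prop}

\begin{proof}
Consider the compact modules $M$ such that $A(\Omega^\infty\Sigma^nM)\in\mathcal A$ for all large $n$. They are closed under shifts and retracts, and under fibers by Lemma~\ref{lem:EM}. They include $\HH\wedge G/K_+$, since
\[ \Omega^\infty\Sigma^n(\HH\wedge G/K_+)\simeq\Map(G/K,\KK_n). \]
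So they include all compact modules. If $M$ is compact and connective, Lemma~\ref{lem:EM} for path fibrations and downward induction on $n$ give $A(\Omega^\infty M)\in\mathcal A$.

Now let $M$ be connective and approximable. Then $\Omega^\infty M$ is of finite type, and the connectivity of $\Omega^\infty M\to\Omega^\infty M_j$ tends to infinity on all fixed sets. Hence $A(\Omega^\infty M)\simeq\colim A(\Omega^\infty M_j)$ lies in $\mathcal A$. By Proposition~\ref{prop:approx} and induction on $s$, this applies to $\TT^{s+1}X$ for every $s\ge0$. We conclude by \eqref{eq:BK}.
\end{proof}

\section{A genuine Steenrod operation of negative degree}\label{sec:operation}

In this section, $K$ is a \emph{proper} subgroup of $G$. We write $\pi=\mathbb R[G/K]=\mathbb R\oplus\tpi$, so that $\tpi\neq0$ and $\tpi^G=0$.

\subsection{Twisting the scalars by a norm}

\begin{defn}
Let $\phi\colon\F\to R$ be the map of $\Einf$-rings
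\[ \F=\HH^K\longrightarrow\Phi^K\HH\simeq\Phi^GN_K^G\HH\longrightarrow\Phi^G\HH=R. \]
If $J$ is an $R$-algebra, possibly nonunital, then $\phi^*J$ denotes $J$ regarded as an $\F$-algebra through $\phi$.
\end{defn}

\begin{lem}\label{lem:twist}
Suppose that $X=\Map(G/K,Y)$ for a space $Y$ of finite type, or that $X$ is a finite $G$-CW complex and $Y=X^G$. Then there is an equivalence of $R$-algebras
\[ \Phi^GA(X)\simeq R\otimes_{\F,\phi}C^*(Y). \]
\end{lem}

\begin{proof}
In the first case, Corollary~\ref{cor:formulas}(3), (4) and \eqref{eq:diag} give
\[ \Phi^GA(X)\simeq R\otimes_{\Phi^K\HH}\Phi^KA(Y)\simeq R\otimes_{\Phi^K\HH}\Phi^K\HH\otimes_{\F}C^*(Y). \]
In the second case $X_+$ and $Y_+$ are stably dualizable, and both sides are $R\wedge F(Y_+,\mathbb S)$.
\end{proof}

Let $C$ be cyclic of order $p$, and write $D(M)=(M^{\wedge p})_{hC}$ for a spectrum $M$. If $J$ is a nonunital $\Einf$-ring and $z\in\pi_{-n}J$, the total power of $z$ is
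\[ P(z)\colon D(S^{-n})\longrightarrow D(J)\longrightarrow J. \]
The Dyer--Lashof operation $P^0$ of degree zero is defined by a class $b\in H_{-n}(DS^{-n};\F)$. For an $R$-algebra $J$, its value in $\phi^*J$ is
\begin{equation}\label{eq:P0}
P^0z\colon S^{-n}\xrightarrow{\ \phi_*b\ }R\wedge D(S^{-n})\xrightarrow{1\wedge P(z)}R\wedge J\longrightarrow J.
\end{equation}
We will need nothing about $b$ beyond its degree.

\begin{thm}\label{thm:vanish}
Let $Z$ be a based $G$-space whose restriction to every proper subgroup is equivariantly contractible, and let $J=\Phi^GF(Z,\HH_\kk)$. Then $P^0=0$ on $\pi_{-n}(\phi^*J)$ for all $n\geq1$.
\end{thm}

\begin{rmk}
The effect of the twist can be seen by hand when $G=C_2$. Consider the $R$-algebra $\mathbb F_2^{tC_2}$, with homotopy $\mathbb F_2[x^{\pm1}]$. Here $\phi$ induces the Tate-valued Frobenius of \cite[\S IV.1]{NS}. The total operation sends $x$ to $x+x^2/s$, where $s$ generates $H^1(BC;\mathbb F_2)$. The usual $P^0$ takes the constant term in $s$, so it fixes $x^i$ for $i\geq0$. The twisted $P^0$ takes the constant term in $\zeta=\phi(s)=s+s^2/x$. So for $i\ge1$ it sends $x^i$ to
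\[ \operatorname{Res}_{s=0}\,(x+x^2/s)^i\,\frac{d\zeta}{\zeta}=\binom{i-1}{i}x^i=0. \]
We will not use this calculation.
\end{rmk}

\subsection{Extended powers and geometric fixed points}

\begin{notn}
Put $\Gamma=G\times C$, and let $\tau$ be the reduced real regular representation of $C$. Let $\Fc$ be the family of subgroups of $\Gamma$ which meet $C$ trivially, so that $E\Fc=E_GC$. Let $\Qc$ be the family of subgroups which do not contain $G$. A $\Gamma$-spectrum $E$ is {\bf $C$-free} if $E\Fc_+\wedge E\simeq E$. For a $\Gamma$-spectrum $E$, we regard $\Phi^GE$ as a $C$-spectrum. The genuine extended power of a $G$-spectrum $M$ is
\[ D_G(M)=(E\Fc_+\wedge N_G^\Gamma M)/C. \]
In particular, $D_G(S^{-n})=\Sigma^{-n}(E\Fc_+\wedge S^{-n\tau})/C$.
\end{notn}

For $C$-free $E$ there is a natural map $\lambda\colon(\Phi^GE)_{hC}\to\Phi^G(E/C)$, which on spaces is the inclusion $E^G/C\subset(E/C)^G$. The only subgroup in $\Fc$ and not in $\Qc$ is $G$. Hence $\Phi^G$ identifies the $C$-free spectra satisfying $E\simeq\tE\Qc\wedge E$ with spectra with $C$-action. On these $\lambda$ is an equivalence, as one checks on the generator $\tE\Qc\wedge C_+$. So in general $\lambda$ has a natural retraction
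\[ q\colon\Phi^G(E/C)\longrightarrow\Phi^G\big((\tE\Qc\wedge E)/C\big)\simeq(\Phi^GE)_{hC}. \]
By \eqref{eq:diag}, this specializes to a natural map $q\colon\Phi^GD_G(M)\to D(\Phi^GM)$.

If $M$ is a nonunital $\Einf^G$-ring and $z\in\pi^G_{-n}M$, we have the genuine power
\[ P_G(z)\colon D_G(S^{-n})\longrightarrow D_G(M)\longrightarrow M. \]

\begin{lem}\label{lem:power}
If $M$ is geometric, then $\Phi^GP_G(z)\simeq P(\Phi^Gz)\circ q$.
\end{lem}

\begin{proof}
For $Q\in\Qc$, the spectrum $\Phi^QN_G^\Gamma M$ is a smash product of copies of $\Phi^{Q\cap G}M=0$. Thus $\lambda$ and $q$ are inverse equivalences between $D(\Phi^GM)$ and $\Phi^GD_G(M)$. The structure map of $\Phi^GM$ is the composite of $\lambda$ with $\Phi^G$ of the structure map of $M$; see \cite[\S2.3]{BWZZ}. The claim now follows from the naturality of $q$ with respect to $z$.
\end{proof}

The Adams isomorphism \cite[II.7.1]{LMS} is a natural equivalence of $G$-spectra $E/C\simeq E^C$ for $C$-free $E$. So for a $G$-representation $V$, a $\Gamma$-map $c'\colon S^V\to E$ corresponds to a $G$-map $c\colon S^V\to E/C$. Likewise, the $C$-map $\Phi^Gc'$ corresponds to an element of $\pi_*(\Phi^GE)_{hC}$.

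\begin{lem}\label{lem:adams}
Suppose $E=\infl\HH\wedge E'$ with $E'$ a $C$-free $\Gamma$-spectrum. Then $q\circ\Phi^Gc$ agrees, up to a unit of $\F$, with the element corresponding to $\Phi^Gc'$.
\end{lem}

\begin{proof}
By naturality we may replace $E$ by $\tE\Qc\wedge E$. For $C$-free spectra of this form, $E^C$ is geometric and $\Phi^G(E^C)\simeq(\Phi^GE)^C$. The two constructions therefore come from two natural equivalences $(\Phi^GE)^C\simeq(\Phi^GE)_{hC}$. These differ by a natural automorphism of the colimit-preserving functor $(-)_{hC}$ on spectra with $C$-action. Such an automorphism is a unit in the stable cohomotopy ring $\pi^0(BC_+)$. In our case $\Phi^GE=R\wedge\Phi^GE'$, where $R$ is an $\F$-module with trivial $C$-action. So the unit acts through its image in $H^0(BC;\F)=\F$.
\end{proof}

\subsection{Construction of the operation}

We now lift $\phi_*b$ to an equivariant homology class. The point is its degree, which exceeds that of $b$ by $\tpi$.

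\begin{prop}\label{prop:class}
For each $n\geq1$ there is a $G$-map
\[ c\colon S^{\tpi-n}\longrightarrow\HH\wedge D_G(S^{-n}) \]
such that $q\circ\Phi^Gc=\phi_*b$ in $\pi_{-n}(R\wedge DS^{-n})$.
\end{prop}

\begin{proof}
Write $\HH_C$ and $\HH_\Gamma$ for $\HH\underline{\mathbb F}_p$ over the groups $C$ and $\Gamma$. The map $S^{-n\tau}\to S^0$ becomes an equivalence after smashing with $\tE\Fc$. So there is a boundary map
\[ \partial\colon\tE\Fc\simeq\tE\Fc\wedge S^{-n\tau}\longrightarrow\Sigma E\Fc_+\wedge S^{-n\tau}. \]
Applying $\Phi^G$ gives the analogous map $\partial\colon\tE C\to\Sigma EC_+\wedge S^{-n\tau}$ of $C$-spectra.

Regard $b$ as an element of $\pi_0^C(\HH_C\wedge EC_+\wedge S^{-n\tau})$. Since
\[ \pi_0^C(\HH_C\wedge S^{-n\tau})=\widetilde H^0(S^{n\tau}/C;\F)=0, \]
we have $b=\partial w$ for some $C$-map $w\colon S^1\to\HH_C\wedge\tE C$.

Next we take the norm of $w$. Let $\Lambda=N_{K\times C}^{\Gamma}\circ\infl$, a symmetric monoidal functor from $C$-spectra to $\Gamma$-spectra. Then $\Lambda(S^1)=S^\pi$, and $\Phi^G\Lambda$ is the identity by \eqref{eq:diag}. The norm structure of $\HH_\Gamma$ gives a map $\nu\colon\Lambda(\HH_C)\to\HH_\Gamma$. Embedding $\pi$ in the regular representation $\rho$ of $G$ gives a map
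\[ j\colon\Lambda(\tE C)=S^{\infty\pi\otimes\tau}\longrightarrow S^{\infty\rho\otimes\tau}=\tE\Fc, \]
which is the identity of $\tE C$ on $G$-fixed points. Let $c'$ be the desuspension of
\[ S^\pi\xrightarrow{\Lambda w}\Lambda(\HH_C)\wedge\Lambda(\tE C)\xrightarrow{\nu\wedge j}\HH_\Gamma\wedge\tE\Fc\xrightarrow{\ \partial\ }\Sigma\,\HH_\Gamma\wedge E\Fc_+\wedge S^{-n\tau}. \]
Then $\Phi^Gc'=(\Phi^G\nu)_*(\partial w)=(\Phi^G\nu)_*b$.

To identify $\Phi^G\nu$, consider the square
\[
\begin{tikzcd}
\Lambda(\infl\F)\simeq\infl N_K^G(\infl\F)\rar\dar&\infl\HH\dar\\
\Lambda(\HH_C)\rar["\nu"']&\HH_\Gamma .
\end{tikzcd}
\]
It commutes, because a map from a connective $\Gamma$-spectrum to $\HH_\Gamma$ is determined by its effect on underlying $\pi_0$. The functor $\Phi^G$ takes the top map to $\infl\phi$. It takes the vertical maps to underlying equivalences of $C$-spectra. Thus $\Phi^G\nu$ becomes $\phi$ after smashing with $EC_+$, and $\Phi^Gc'=\phi_*b$.

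Finally, $\infl\HH\to\HH_\Gamma$ is an equivalence on every subgroup in $\Fc$. So the target of $c'$ is $\infl\HH\wedge E\Fc_+\wedge S^{-n\tau}$, whose $C$-orbits are $\Sigma^n\HH\wedge D_G(S^{-n})$. The Adams isomorphism turns $c'$ into a map $c$. By Lemma~\ref{lem:adams}, a unit multiple of $c$ has the required property.
\end{proof}

\begin{defn}
Let $Z$ be any based $G$-space and $M=F(Z,\HH_\kk)$. For $z\in\pi_{-n}^GM=\widetilde\HH^n_G(Z;\underline\kk)$, define $\Theta(z)\in\widetilde\HH_G^{n-\tpi}(Z;\underline\kk)$ to be the slant product
\[ S^{\tpi-n}\xrightarrow{\ c\ }\HH\wedge D_G(S^{-n})\xrightarrow{1\wedge P_G(z)}\HH\wedge M\longrightarrow M. \]
\end{defn}

\begin{proof}[{\bf Proof of Theorem~\ref{thm:vanish}}]
The operation $\Theta$ is natural for all based $G$-spaces. Its universal example is $K(\kk,n)$ with the trivial action, and
\[ \widetilde\HH_G^{n-\tpi}\big(K(\kk,n);\underline\kk\big)\cong\widetilde H^n\big((S^{\tpi}/G)\wedge K(\kk,n);\kk\big). \]
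As $\tpi\neq0$, the space $S^{\tpi}/G$ is connected and the smash product is $n$-connected. So this group vanishes, and $\Theta=0$.

For $Z$ as in the theorem, $M$ is geometric. Hence every element of $\pi_{-n}J$ has the form $\Phi^Gz$. By Lemma~\ref{lem:power} and Proposition~\ref{prop:class}, $\Phi^G\Theta(z)$ is the composite \eqref{eq:P0} for $\Phi^Gz$. Therefore $P^0(\Phi^Gz)=0$.
\end{proof}

\section{Maps of cochain algebras}\label{sec:maps}

We now combine the previous two sections with the nonequivariant theory. Write $\Map_{\F}$ for spaces of maps of $\Einf$-$\F$-algebras.

\begin{thm}[Mandell \cite{Man01}]\label{thm:mandell}\leavevmode
\begin{enumerate}
\item Let $n\ge1$, and let $\F\{x\}$ be the free $\Einf$-algebra on a class in $\pi_{-n}$. Then $C^*(\KK_n)$ is the pushout of
\[ \F\xleftarrow{\ 0\,\leftarrow\,x\ }\F\{x\}\xrightarrow{\ x\,\mapsto\,x-P^0x\ }\F\{x\}. \]
\item If $Y$ is a connected, nilpotent, $p$-complete space of finite type, then $Y\to\Map_{\F}(C^*(Y),\kk)$ is an equivalence.
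\end{enumerate}
\end{thm}

Part (2) extends to finite disjoint unions, as $\kk$ has no nontrivial idempotents. So it applies to each $\TT^{s+1}Y$ when $Y$ is any space of finite type. The totalization of $\TT^{\bullet+1}Y$ is the Bousfield--Kan completion \cite{BK}. Thus \eqref{eq:BK}, for the trivial group, gives a natural equivalence under $Y$
\begin{equation}\label{eq:completion}
\Map_{\F}(C^*(Y),\kk)\simeq Y^\wedge_p .
\end{equation}

\subsection{Isotropy separation}

\begin{notn}
The functor $A_\kk$ takes colimits of $G$-spaces to limits of algebras. So each $B\in\CAlg(\HH)$ determines a $G$-space $\Spec B$ with
\[ \Map^G(Y,\Spec B)\simeq\Map_{\CAlg(\HH)}(B,A_\kk(Y)). \]
The fixed set $(\Spec B)^Q$ is the space of algebra maps $B\to\HH_\kk$ in $Q$-spectra. We write $\eta\colon X\to\Spec A(X)$ for the unit.
\end{notn}

Put $R_\kk=\Phi^G\HH_\kk$ and $R^t_\kk=\Phi^GA_\kk(E\Pc)$. In this subsection, $K$ is a proper subgroup of $G$ and $\phi$ is as in Section~\ref{sec:operation}.

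\begin{prop}\label{prop:tate}
For every space $Y$ of finite type, the map
\[ \Map_{\F}(C^*(Y),\phi^*R_\kk)\longrightarrow\Map_{\F}(C^*(Y),\phi^*R^t_\kk) \]
is an equivalence.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:gen} for the trivial group, we may take $Y=\KK_n$ with $n\ge1$. Call the map $r_n$, and base both spaces at the augmentation. Lemma~\ref{lem:EM} gives $r_n\simeq\Omega r_{n+1}$. So it suffices to show that, for $n\geq2$, the fiber of $r_n$ over the basepoint is contractible.

The fiber of $R_\kk\to R_\kk^t$ is the nonunital algebra $J=\Phi^GF(\tE\Pc,\HH_\kk)$. The fiber of $r_n$ is the space of nonunital algebra maps $\widetilde C^*(\KK_n)\to\phi^*J$. For $n\ge2$ the augmentation of $C^*(\KK_n)$ is unique up to homotopy, so Theorem~\ref{thm:mandell}(1) is a presentation of augmented algebras. It identifies our space with the fiber of the self-map of $\Omega^\infty\Sigma^nJ$ induced by $x\mapsto x-P^0x$.

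On $\pi_i$, for $i\geq0$, this self-map is the operation $1-P^0$ on $\pi_{-n}$ of the nonunital algebra
\[ \phi^*\Omega^iJ=\phi^*\Phi^GF(S^i\wedge\tE\Pc,\HH_\kk). \]
By Theorem~\ref{thm:vanish} it is the identity. Hence the fiber is contractible.
\end{proof}

\begin{cor}\label{cor:proper}
Let $X$ be as in Lemma~\ref{lem:twist}, and put $\mathcal X=\Spec A(X)$. Then $\mathcal X^G\to\Map^G(E\Pc,\mathcal X)$ is an equivalence.
\end{cor}

\begin{proof}
We map $A(X)$ into the isotropy separation square, which is a pullback in $\CAlg(\HH)$:
\[
\begin{tikzcd}
\HH_\kk\rar\dar&\tE\Pc\wedge\HH_\kk\dar\\
A_\kk(E\Pc)\rar&\tE\Pc\wedge A_\kk(E\Pc).
\end{tikzcd}
\]
The left column gives the map in question. Maps from $A(X)$ to the right column are maps of $R$-algebras from $\Phi^GA(X)$ to $R_\kk$ and to $R^t_\kk$. By Lemma~\ref{lem:twist}, the right column therefore gives the equivalence of Proposition~\ref{prop:tate}.
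\end{proof}

\subsection{Fixed points, mapping spaces and operations}

\begin{proof}[{\bf Proof of Main Theorem~\ref{main2}}]
Let $\mathcal A$ consist of the algebras $B$ for which
\[ \Psi\colon\Map_{\CAlg(\HH)}(B,\HH_\kk)\longrightarrow\Map_{\F}(\Psi B,\kk) \]
is an equivalence. It is closed under colimits, since $\Psi$ preserves them. For $B=A(X)$, Corollary~\ref{cor:formulas}(2) and \eqref{eq:completion} identify the target with $(X^G)^\wedge_p$, and identify $\Psi\circ\eta^G$ with the completion map. So we must show that $A(X)\in\mathcal A$ for all $X$ of finite type.

We induct on $|G|$. By Proposition~\ref{prop:gen}, we may take $X=\Map(G/K,\KK_n)$. Its fixed sets are finite products of copies of $\KK_n$, so they are $p$-complete. Thus it suffices to show that $\eta^G$ is an equivalence. Put $\mathcal X=\Spec A(X)$.

Suppose $K=G$. Then $A(X)=\HH\otimes_{\F}C^*(\KK_n)$, and the $G$-fixed point spectrum of $\HH_\kk$ is $\kk$. Hence $\mathcal X^G=\Map_{\F}(C^*(\KK_n),\kk)$, and Theorem~\ref{thm:mandell}(2) applies.

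Suppose $K\neq G$, and consider the square
\[
\begin{tikzcd}
X^G\rar["\eta^G"]\dar&\mathcal X^G\dar\\
\Map^G(E\Pc,X)\rar&\Map^G(E\Pc,\mathcal X).
\end{tikzcd}
\]
The left map is an equivalence, because $X$ is coinduced from $K$ and $E\Pc$ is $K$-equivariantly contractible. The bottom map is an equivalence, because $\eta^Q$ is one for each proper subgroup $Q$ by induction. The right map is an equivalence by Corollary~\ref{cor:proper}. Hence so is $\eta^G$.
\end{proof}

\begin{proof}[{\bf Proof of Main Theorem~\ref{main1}}]
Now $G$ is any finite group. Let $P$ be a Sylow $p$-subgroup. Restriction followed by transfer is multiplication by $|G/P|$, so every $\HH$-module $M$ is a retract of $F(G/P_+,M)$. This has two consequences. First, $A(Y)\simeq A(E\Fc_p\times Y)$, and similarly for $A_\kk$. Second, restriction to $P$ detects equivalences of $\HH$-modules, so $A_\kk(X)\simeq\HH_\kk\otimes A(X)$ by Corollary~\ref{cor:formulas}(3). Therefore
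\[ \Map_{\CAlg(\HH_\kk)}\big(A_\kk(X),A_\kk(Y)\big)\simeq\Map^G\big(E\Fc_p\times Y,\Spec A(X)\big), \]
and the map in the theorem is composition with $\eta$. By Main Theorem~\ref{main2}, $\eta$ is an equivalence on the fixed points of every $p$-subgroup. All isotropy groups of $E\Fc_p\times Y$ are $p$-groups, so the map is an equivalence.

If $G$ is a $p$-group then $E\Fc_p$ is a point, and we obtain full faithfulness. An equivalence $A(X)\simeq A(Y)$ gives $A_\kk(X)\simeq A_\kk(Y)$ by base change, and hence $X\simeq Y$.
\end{proof}

\begin{proof}[{\bf Proof of Main Theorem~\ref{main3}}]
Let $f\colon A(X)\to A(Y)$ be a map of algebras, and let $\theta\colon\HH^\alpha_K\to\HH_L^\beta$ be an operation. We may replace $Y$ by $E\Fc_p\times Y$. The functor $\HH_K^\alpha$ is represented by
\[ W=\Map_K(G,\Omega^\infty\Sigma^\alpha\HH), \]
with universal class $\iota$. The fixed sets of $W$ are finite products of spaces $\KK_n$ with $n\ge0$. So $W$ is $p$-complete and of finite type.

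Let $\xi\colon X\to W$ classify a class $x$. By Main Theorem~\ref{main1}, the composite
\[ A(W)\xrightarrow{\ \xi^*\ }A(X)\xrightarrow{\ f\ }A(Y)\longrightarrow A_\kk(Y) \]
is induced by a $G$-map $g\colon Y\to W$. The last arrow is split injective as a map of modules. Hence $f\xi^*=g^*$ on cohomology, in all degrees and for all subgroups. It follows that
\[ f(\theta(x))=f\xi^*\theta(\iota)=g^*\theta(\iota)=\theta(g^*\iota)=\theta(f(x)).\qedhere \]
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{cor:sullivan}}]
Put $\mathcal X=\Spec A(X)$. Its underlying space with $G$-action is $X^\wedge_p$, by \eqref{eq:completion}. Main Theorem~\ref{main2}, with its naturality for the inclusion $X^G\subset X$, identifies the map of the corollary with $\mathcal X^G\to\mathcal X^{hG}$.

We may assume $G\neq1$. By induction on $|G|$, the map $\mathcal X\to\Map(EG,\mathcal X)$ is an equivalence on the fixed points of all proper subgroups. Hence
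\[ \Map^G(E\Pc,\mathcal X)\simeq\Map^G(E\Pc\times EG,\mathcal X)\simeq\mathcal X^{hG}. \]
Since $X$ is finite, Corollary~\ref{cor:proper} identifies the left side with $\mathcal X^G$.
\end{proof}

\end{document}
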